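\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Sym}{Sym}

\title{The Theta invariant of a knot is its two-loop polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The invariant $\theta$ of Bar-Natan and van der Veen is a two-variable knot polynomial built from the inverse of an Alexander matrix. By studying that matrix along the bands of a Seifert surface, we prove their conjecture that $\theta$ is the two-loop polynomial of the Kontsevich integral. As consequences, $\theta$ satisfies the conjectured genus bound and has the conjectured symmetries, while the two-loop polynomial has integer coefficients and can be computed in polynomial time.
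\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The invariant $\Theta=(\Delta,\theta)$ of Bar-Natan and van der Veen \cite{BV} assigns to a knot $K$ its Alexander polynomial $\Delta_K(T)$ and a second polynomial $\theta_K(T_1,T_2)$. The latter is a sum over the crossings and pairs of crossings of a diagram. It can be evaluated on knots with hundreds of crossings, and it separates tabulated knots remarkably well. Its invariance is proved by checking Reidemeister moves, which does not reveal what it measures.

The two-loop polynomial $Q_K(T_1,T_2)$ is the term that follows the Alexander polynomial in the loop expansion of the Kontsevich integral (see \cite{Ro,Kr,GK}). Its definition is poorly suited to computation, but a good deal is known about its topology. In particular, Ohtsuki \cite{Oh2} proved that the Seifert genus $g(K)$ satisfies
\begin{equation}\label{eq:ohtsuki}
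\deg_{T_1}Q_K\leq 2g(K),
\end{equation}
where $\deg_{T_1}$ is the largest exponent of $T_1$.

It is conjectured in \cite{BV} that the two polynomials coincide. We prove this conjecture.

\begin{thm}\label{thm:main}
For any knot $K$ in $S^3$, we have $\theta_K(T_1,T_2)=Q_K(T_1,T_2)$.
\end{thm}

Together with \eqref{eq:ohtsuki}, this settles the genus conjecture of \cite{BV}.

\begin{cor}\label{cor:genus}
For any knot $K$, we have $\deg_{T_1}\theta_K\leq 2g(K)$.
\end{cor}

The closest earlier result is due to Murugesan \cite{Mu}, who showed that $\theta$ recovers the one-variable Rozansky--Overbay invariant. The two-variable identification is widely expected and is sometimes used as terminology, as in \cite{GLi}, but we know of no earlier proof.

Our method comes from the genus bound of Kohli and Tahar for the Links--Gould invariant \cite{KT}. They present a knot as the boundary of a disk with bands. They then find a change of basis after which the two strands of a band no longer depend on the parameter that colors the knot. We make such a change of basis in the linear system that defines $\theta$. Each band then carries one conserved quantity, its \emph{current}, and the variable $T$ appears only where the bands meet the disk. We show that when four or more bands are braided by an iterated commutator, $\theta$ sees nothing but their currents. These moves are numerous enough to locate $\theta$ inside the Kontsevich integral.

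Bands are used for genus bounds in \cite{Oh2,BV2,LNV,GLN} as well. The study of the loop expansion through moves that preserve the Alexander module is due to Garoufalidis and Rozansky \cite{GR}, and the Borromean move on bands to Naik and Stanford \cite{NS}. From \cite{BV} we need the invariance of $\theta$ and its computed values on six knots.

\subsection*{Organization of the paper}
Section~\ref{sec:bands} finds the effect on $\theta$ of a commutator move (Proposition~\ref{prop:move}). Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}, and its consequences are collected in Section~\ref{sec:cons}. Two computational lemmas are proved in the Appendix.

\subsection*{Conventions}
Knots are oriented and are drawn as long knots. We set $\K=\Q(T_1,T_2)$ and $T_3=T_1T_2$. For a function $f$ of $T$ we write $f_\nu=f(T_\nu)$ and $\bar f=f(T^{-1})$. We put
$$u=1-T^{-1},\qquad y=T-2+T^{-1},\qquad \theta_0=\frac{\theta}{\Delta_1\Delta_2\Delta_3},\qquad Q_0=\frac{Q}{\Delta_1\Delta_2\Delta_3},$$
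where $\Delta\in 1+y\Z[y]$. The field $\K$ is embedded in $\Bbbk((h))$, with $\Bbbk=\Q(\lambda)$, by $T_1=e^h$ and $T_2=e^{\lambda h}$.

The group $W$ of order $12$ acts on the torus $\{t_1t_2t_3=1\}$ by permutations and simultaneous inversion, and $\Sym f$ is the sum of the $W$-translates of $f$. We view $Q$ as a function on this torus through $(t_1,t_2,t_3)=(T_1,T_2,T_3^{-1})$. Its normalizations in the literature differ by a constant. We fix that constant by requiring, for the left-handed trefoil (see \cite{Oh1}),
\begin{equation}\label{eq:trefoil}
Q_{3_1}=\sum_{i\neq j}t_it_j^{-1}-\sum_i\,(t_i^2+t_i^{-2}).
\end{equation}

\section{Green functions along the bands of a Seifert surface}\label{sec:bands}

\subsection{Definition of $\theta$}
Draw a long knot so that the strands point upward at each crossing and at both ends. An edge $e$ has a rotation number $\varphi_e$ and, unless it is the last edge, a successor $e^+$. A crossing is a triple $c=(s,i,j)$, where $s$ is its sign and $i,j$ are its incoming upper and lower edges. With $E_{ef}$ the matrix units, set
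$$A=I-\sum_c\big(T^sE_{ii^+}+(1-T^s)E_{ij^+}+E_{jj^+}\big),\qquad G=(g_{ef})=A^{-1}.$$
Then $\det A$ is $\Delta$ times a power of $T$. Write $g_{\nu ef}=g_{ef}(T_\nu)$. Following \cite{BV},
\begin{equation}\label{eq:theta}
\theta_0=\sum_cF_1(c)+\sum_{c_0,c_1}F_2(c_0,c_1)+\sum_e\varphi_e\,(g_{3ee}-\tfrac12).
\end{equation}
The first summand is
\begin{align*}
F_1(c)={}&s\big[\tfrac12-g_{3ii}+T_2^sg_{1ii}g_{2ji}-T_2^sg_{3jj}g_{2ji}-(T_2^s-1)g_{3ii}g_{2ji}+(T_3^s-1)g_{2ji}g_{3ji}\\
&\quad-g_{1ii}g_{2jj}+2g_{3ii}g_{2jj}+g_{1ii}g_{3jj}-g_{2ii}g_{3jj}\big]\\
&+\frac{s}{T_2^s-1}\big[(T_1^s-1)T_2^s\,g_{1ji}\,(g_{3jj}-g_{2jj}+T_2^sg_{2ji})\\
&\quad+(T_3^s-1)\,g_{3ji}\,\big(1-T_2^sg_{1ii}+g_{2ij}+(T_2^s-2)g_{2jj}-(T_1^s-1)(T_2^s+1)g_{1ji}\big)\big].
\end{align*}
To write the second, introduce the trilinear forms
$$r_0(c)=(T_1^s-1)\,x_{1i}\,(T_2^sx_{2i}-x_{2j})\,p_{3j},\qquad r_1(c)=\frac{s(T_3^s-1)}{T_2^s-1}\,p_{1j}\,(p_{2i}-p_{2j})\,x_{3i}.$$
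Then $F_2(c_0,c_1)$ is the product $r_0(c_0)r_1(c_1)$ with each $p_{\nu e}x_{\nu f}$ replaced by $g_{\nu ef}$.

\begin{thm}[Bar-Natan and van der Veen \cite{BV}]\label{thm:BV}
The sum \eqref{eq:theta} is a knot invariant. On the left-handed trefoil, $\theta$ takes the value \eqref{eq:trefoil}. It vanishes on the amphichiral knots $4_1$, $6_3$, $8_3$, $8_9$ and $8_{12}$.
\end{thm}

These six values belong to the computation of $\Theta$ on the Rolfsen table in \cite{BV}. They are used only in Section~\ref{sub:oneloop}.

\begin{defn}
A polynomial over $\K$ in the entries of three matrices is \emph{short} if each of its monomials has at most two factors, and no two factors come from the same matrix.
\end{defn}

Thus $F_1(c)$ is short in $G_1,G_2,G_3$. We freely subdivide edges, with a term $-E_{ee^+}$ in $A$ for each new vertex. This changes neither the diagonal entries of $G$ nor its entries between incoming edges of crossings, so it preserves \eqref{eq:theta}.

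\begin{lem}\label{lem:finite}
Each coefficient of $\theta_0\in\Bbbk[[h]]$ is a finite type invariant, additive under connected sum.
\end{lem}

\begin{proof}
For a concatenation of two diagrams, $G$ is block triangular, and its diagonal blocks are the matrices of the two summands. If $c_0$ and $c_1$ lie in different summands, one of the factors $g_{1j_1i_0}$, $g_{3j_0i_1}$ of $F_2(c_0,c_1)$ vanishes. This proves additivity.

Now fix the underlying plane curve. The matrix $A|_{T=1}$ does not depend on the choices of over and under. The difference $A-A|_{T=1}$ is a sum of terms of order $h$, each depending on one crossing. The coefficients of $F_1$ and $F_2$ are regular at $h=0$. Expanding $A^{-1}$ shows that the coefficient of $h^n$ in $\theta_0$ is a sum of terms, each depending on at most $n+2$ crossings. It therefore has type at most $n+2$.
\end{proof}

\subsection{Replacing a tangle}
Let $\tau$ be a tangle diagram without closed components. Its matrix $A^\tau$ is defined as above, and it has an inverse $G^\tau$ because its determinant is $1$ at $T=1$. A \emph{$p$-solution}, respectively an \emph{$x$-solution}, is a function on the edges such that at each crossing
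\begin{equation}\label{eq:sol}
p_j=p_{j^+},\quad p_i-p_j=T^s(p_{i^+}-p_j),\qquad\text{respectively}\qquad x_{i^+}=T^sx_i,\quad x_{j^+}=x_j+(1-T^s)x_i.
\end{equation}
Solutions are constant across subdivision points. The columns of $G^\tau$ at the exit edges form a basis of the $p$-solutions. Its rows at the entry edges form a basis of the $x$-solutions. The block of $G^\tau$ from entries to exits is the \emph{Burau matrix} $\beta(\tau)$.

We regard $r_0(\tau)=\sum_cr_0(c)$ and $r_1(\tau)=\sum_cr_1(c)$ as trilinear forms on solutions, where the index $\nu$ means that $T=T_\nu$. They are thus forms in the boundary values. The triple $(\beta,r_0,r_1)$ is the \emph{boundary data} of $\tau$.

\begin{lem}\label{lem:R2}
Second Reidemeister moves preserve the boundary data.
\end{lem}

\begin{proof}
Let $c=(s,i,j)$ and $c'=(-s,i',j')$ be the two crossings, with $i'=i^+$. By \eqref{eq:sol}, a solution has the same value at both ends of each of the two strands. So solutions before and after the move correspond, and $\beta$ is preserved.

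The quantity $(T^s-1)x_i$ takes opposite values at $c$ and $c'$. The quantities $p_j$ and $s(p_i-p_j)/(T^s-1)$ take equal values. So does
$$T^sx_i-x_j=x_{i^+}-x_j=x_i-x_{j^+},$$
using $j'=j^+$ if the strands are parallel and $j=(j')^+$ otherwise. Hence $r_0(c)+r_0(c')=r_1(c)+r_1(c')=0$.
\end{proof}

\begin{lem}\label{lem:local}
Let $\tau$ have the same boundary data as a crossingless tangle $\tau_0$. There is a short polynomial $\Phi$, depending only on $\tau$ and $\tau_0$, with the following property. Replacing $\tau_0$ by $\tau$ in any knot diagram adds to $\theta_0$ the value of $\Phi$ on the restrictions of $G_1,G_2,G_3$ to the edges of $\tau_0$.
\end{lem}

\begin{proof}
Subdivide the edges at the boundary of the tangle. Split the matrix of the new diagram into inner and outer blocks, $A=\left(\begin{smallmatrix}A^\tau&-E\\-E'&A^o\end{smallmatrix}\right)$. Here $E$ is supported on the exit edges and $E'$ on the entry edges. Then
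$$G=\begin{pmatrix}G^\tau+G^\tau XG^\tau&G^\tau EH\\HE'G^\tau&H\end{pmatrix},\qquad H=(A^o-E'G^\tau E)^{-1},\quad X=EHE'.$$
The matrices $H$ and $X$ depend on $\tau$ only through $\beta(\tau)$. So the terms of \eqref{eq:theta} that lie outside the tangle are the same for $\tau$ and $\tau_0$.

Fix an outer crossing $c_1$. The sum of $F_2(c_0,c_1)$ over the inner $c_0$ is $r_0(\tau)$ evaluated on solutions whose boundary values are determined by $H$. It is therefore unchanged. The same holds with $c_0$ and $c_1$ exchanged.

The inner terms form a polynomial in $X_1,X_2,X_3$, of degree at most one in each. Its cubic part is the contraction of $r_0(\tau)$ with $r_1(\tau)$, which is zero. What remains is short. Finally, the restriction of $G$ to $\tau_0$ is $I+X$.
\end{proof}

\subsection{Change of basis}
A \emph{band} is an oriented planar curve, the core, doubled into two antiparallel strands. The \emph{forward} strand runs on the right of the core, and the \emph{backward} strand on its left. A \emph{site} is a cross-section of a band, made of a forward edge $e$ and a backward edge $e'$. For a $p$-solution we call $z=p_e$ the \emph{position} and $\pi=p_e-p_{e'}$ the \emph{current}.

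\begin{lem}\label{lem:band}
At a crossing of sign $\epsilon$ between two bands, both currents and the position of the lower band are unchanged. The position of the upper band increases by $\epsilon u\pi$, where $\pi$ is the current of the lower band.
\end{lem}

\begin{proof}
A $p$-solution is constant along a lower strand. Let $\epsilon=1$, and let $z$ and $z-\pi$ be the values on the lower band. The forward upper strand first crosses the backward lower strand negatively, and then the forward one positively. Its successive values $v_0,v_1,v_2$ satisfy
$$v_0-(z-\pi)=T^{-1}\big(v_1-(z-\pi)\big),\qquad v_1-z=T(v_2-z).$$
Hence $v_2=v_0+u\pi$. On the backward upper strand both the direction and the signs are reversed, so the same equations hold. For $\epsilon=-1$ the two lower strands exchange roles.
\end{proof}

In the basis $(z,u\pi)$, a band crossing therefore does not depend on $T$. This is our counterpart of the change of basis in \cite{KT}.

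\subsection{Band surfaces}
A \emph{handle} is a pair of bands $(a,b)$ attached to the top of a disk. From left to right, its feet are the start of $a$, the start of $b$, the end of $a$ and the end of $b$. A \emph{band surface} is a disk with handles attached side by side, whose bands cross arbitrarily above the disk. We also allow \emph{fingers}. These are bands that start on the disk, outside the handles, and have a free end. The boundary is cut open at the bottom of the disk. It runs through each handle in the order
\begin{equation}\label{eq:order}
b\text{ backward},\quad a\text{ forward},\quad b\text{ forward},\quad a\text{ backward}.
\end{equation}

For bands $k,l$ belonging to handles, let $V_{kl}$ be the signed number of crossings of $k$ over $l$. This is a Seifert matrix, and $V-V^t=J$, where $J_{ab}=-J_{ba}=1$ on each handle.

The column $f\mapsto g_{fe}$ satisfies the $p$-equations except for a unit source at $e$. The \emph{dipole} at a site $(e,e')$ is the function $f\mapsto g_{fe}-g_{fe'}$. Across that site, its position drops by $1$ and its current is unchanged.

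\begin{lem}\label{lem:dipole}
A dipole on band $l$ produces the current $\ell_{kl}$ on band $k$, where $\ell=(V^t-T^{-1}V)^{-1}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:band}, each band has a constant current, which is zero on a finger. The position of band $k$ increases in total by $d_k=u(V\pi)_k-\delta_{kl}$. Let $z_k$ be its initial position. The three junctions in \eqref{eq:order} give
$$z_b-\pi_b=z_a,\qquad z_a+d_a=z_b,\qquad z_b+d_b=z_a+d_a-\pi_a.$$
So $d=J\pi$, and $(uV-J)\pi$ is the $l$-th basis vector. Finally, $uV-J=V^t-T^{-1}V$.
\end{proof}

We set $L=u\ell=(V-u^{-1}J)^{-1}$. Up to sign and transposition, this is the matrix of equivariant linking numbers of the meridians of the bands, see \cite{PY}.

Start from standard handles, in which $a$ crosses once over $b$ and there are no other crossings. Their matrix $L_0$ has entries $(L_0)_{ab}=u$ and $(L_0)_{ba}=\bar u$, and no others. Adding negative clasps, recorded by a symmetric matrix $C$, gives $L=(L_0^{-1}-C)^{-1}$. If $L_0C$ is nilpotent, then $\Delta=1$ and
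\begin{equation}\label{eq:paths}
L=L_0+L_0CL_0+L_0CL_0CL_0+\cdots.
\end{equation}

\begin{defn}
A \emph{chain} of length $k$ consists of standard handles $(a_1,b_1),\dots,(a_k,b_k)$, with one negative clasp between $b_i$ and $a_{i+1}$ for each $i<k$. Its \emph{ends} are $a=a_1$ and $b=b_k$.
\end{defn}

By \eqref{eq:paths}, the ends of a chain satisfy
\begin{equation}\label{eq:chain}
L_{ab}=u^k,\qquad L_{ba}=\bar u^k,\qquad L_{aa}=L_{bb}=0.
\end{equation}

\subsection{Commutator moves}
Let $A_{im}=\sigma_{m-1}\cdots\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\cdots\sigma_{m-1}^{-1}$ be the usual pure braid words. For $m\geq4$, set
$$\omega_m=[\cdots[[A_{1m},A_{2m}],A_{3m}],\dots,A_{m-1,m}].$$
All linking numbers of $\omega_m$ vanish. Deleting any one strand leaves a word that reduces freely to the empty word.

Any $m$ sites of a band surface can be brought side by side, with cores pointing upward, by an isotopy of the surface. Several of them may lie on the same band. The \emph{commutator move} at these sites inserts $\omega_m$ into the bands. We write $L_{kl}$ for the entry of $L$ at the bands that carry the $k$-th and $l$-th sites.

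Restrict $G$ to the $2m$ edges $e_k,e_k'$ of the sites. Subtract $1$ from the entries $(e_k,e_k)$, $(e_k,e_k')$ and $(e_k',e_k')$. Then rewrite the result in the basis of \emph{position indices} $e_k$ and \emph{current indices} $e_k-e_k'$, and call this matrix $Y$. By Lemma~\ref{lem:dipole}, its entries between two current indices on handles are those of $\ell$.

\begin{lem}\label{lem:density}
Fix $k\leq m$. Consider all band surfaces with $m$ sites, of which the $k$-th lies on a finger and the others on handles. Their triples $(Y_1,Y_2,Y_3)$ form a Zariski dense subset of the $\K$-vector space of triples whose $k$-th current row and column vanish.
\end{lem}

This lemma is proved in the Appendix.

\begin{prop}\label{prop:move}
A commutator move with $m\geq5$ preserves $\theta_0$. A commutator move at four sites on handles adds to $\theta_0$ a linear combination of the products
$$L_{k_1k_2}(T_\nu)\,L_{k_3k_4}(T_{\nu'}),\qquad\{k_1,k_2,k_3,k_4\}=\{1,2,3,4\},\quad\nu\neq\nu',$$
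with coefficients in $\K$ that depend neither on the surface nor on the sites.
\end{prop}

\begin{proof}
Let $\tau$ be the double of $\omega_m$. Since the linking numbers vanish, Lemma~\ref{lem:band} shows that $\beta(\tau)$ is the identity. A solution of either kind is thus described by one position and one current per band, where the current of an $x$-solution is $x_e-x_{e'}$.

Cap off the $k$-th band at the top. The solutions on the capped tangle are the solutions on $\tau$ whose $k$-th current vanishes. Second Reidemeister moves retract the cap along its band and then cancel the remaining word. By Lemma~\ref{lem:R2}, the forms $r_0(\tau)$ and $r_1(\tau)$ vanish when their $k$-th current variables are set to zero. So each of their monomials contains a current of every band. These forms are cubic and $m\geq4$, hence they are zero.

Lemma~\ref{lem:local} now shows that the move adds to $\theta_0$ a fixed short polynomial $\Phi(Y_1,Y_2,Y_3)$. If the $k$-th site lies on a finger, then retracting the finger shows that the move does not change the knot. In that case $\Phi$ takes the value $0$, by Theorem~\ref{thm:BV}. By Lemma~\ref{lem:density}, each monomial of $\Phi$ contains the $k$-th current index, and this holds for every $k$. A monomial of a short polynomial has at most four indices. Thus $\Phi=0$ if $m\geq5$. If $m=4$, the indices of each monomial are exactly the four current indices.
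\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Lemma~\ref{lem:finite}, $\theta_0$ is a linear function of the connected part of the Kontsevich integral. We determine this function on diagrams with at least three loops, then with two loops, and finally with one.

\subsection{The two-loop polynomial}
We use the standard theory of Jacobi diagrams \cite{BN}. The weight system of an additive finite type invariant vanishes on products. It is determined by its values on connected uni-trivalent diagrams, with legs attached to the line by symmetrization. These diagrams are graded by their number of loops.

The one-loop part of the logarithm of the Kontsevich integral is $-\frac12\log\Delta$, up to the contribution of the unknot. Two-loop diagrams with $n\geq1$ legs form the degree $n$ part of $\Q[h_1,h_2]^W$, where $t_i=e^{h_i}$. The two-loop part of the logarithm is, up to normalization, the Taylor series of $Q_0$ \cite{Ro,Kr,GK}. Here $Q$ is a $W$-invariant Laurent polynomial that vanishes at $(1,1)$. The function $Q_0$ is additive and changes sign under mirror image, see \cite{Oh1,Oh2}.

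In particular, the Taylor coefficients of $\log\Delta$ and $Q_0$ are additive finite type invariants. In each degree, their weight systems span all weight systems that vanish on products and on connected diagrams with at least three loops.

\begin{thm}[Garoufalidis--Rozansky \cite{GR}, Garoufalidis--Kricker \cite{GK}; see also \cite{GT}]\label{thm:clasper}
Let $\Delta_K=1$. Consider a tree clasper with $m\geq4$ leaves, each having linking number zero with $K$. Surgery on it preserves $\Delta$, and preserves $Q$ if $m\geq5$. If $m=4$, it changes $Q$ by a universal nonzero multiple of its complete contraction. This is the sum, over the pairings of the leaves, of the two-loop graphs whose new edges carry the equivariant linking numbers of the paired leaves. A theta graph with coherently oriented edges labeled $f$, $f'$ and $1$ stands for $\Sym\big(f(t_1)f'(t_2)\big)$.
\end{thm}

By Habiro's clasper calculus \cite{Ha}, $\omega_m$ is obtained from the trivial braid by surgery on a comb-shaped tree with one leaf on each strand, followed by surgeries on trees with more than $m$ leaves. After doubling, all the leaves are meridians of bands. So Theorem~\ref{thm:clasper} applies to commutator moves, with linking numbers given by $L$. For $m=4$, one vertex of the comb carries the leaves $1,2$ and the other carries the leaves $3,4$.

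\subsection{Diagrams with at least three loops}

\begin{defn}
A commutator move on a band surface with $\Delta=1$ is \emph{silent} if $m\geq5$, or if $m=4$ and three of its sites lie on a band $a$ with $L_{aa}=0$.
\end{defn}

In the second case, every pairing of the four sites contains a pair on $a$. By Proposition~\ref{prop:move} and Theorem~\ref{thm:clasper}, silent moves preserve $\theta_0$, $Q_0$ and $\Delta$.

\begin{prop}\label{prop:loops}
Let $v$ be an additive finite type invariant with values in $\Bbbk$. If $v$ is preserved by silent moves, then it is a linear combination of Taylor coefficients of $\log\Delta$ and of $Q_0$.
\end{prop}

\begin{proof}
Let $v$ have type $n$ and weight system $w$. It suffices to show that $w$ vanishes on connected diagrams with $\mu\geq3$ loops. Indeed, subtracting Taylor coefficients of $\log\Delta$ and $Q_0$ then lowers the type and preserves the hypotheses, and we conclude by induction on $n$.

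Reordering the legs of a connected diagram on the line changes it by connected diagrams with more loops. By descending induction on $\mu$, we may therefore attach the legs in any order we like.

\emph{Step 1: cutting the diagram.} By the AS relation, we may assume that the diagram $\Gamma$ is a trivalent graph with single legs attached to its edges. By the IHX relation, we may push all legs off a spanning tree. They then lie on $q\geq1$ edges outside that tree, in numbers $k_1,\dots,k_q\geq1$. Remove the legs and cut these $q$ edges. We obtain a connected diagram $\Gamma'$ with $2q$ legs and $\mu-q$ loops.

Take the band surface made of $q$ chains, of lengths $k_1,\dots,k_q$. Attach the two legs of $\Gamma'$ from the $i$-th cut to the cores of the two ends of the $i$-th chain. Draw one chord between the cores at each clasp. Each core now carries exactly one leg.

Doubling the cores turns this into a sum of diagrams on the knot, in which each leg goes to the forward strand with sign $+$ or to the backward strand with sign $-$. For legs $\xi$ on $a$ and $\eta$ on $b$, the order \eqref{eq:order} gives
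$$-\eta\xi+\eta\xi+\xi\eta-\eta\xi=\xi\eta-\eta\xi.$$
By the STU relation, each handle therefore joins its two legs at a trivalent vertex with one leg on the knot. The resulting diagram is $\pm\Gamma$.

\emph{Step 2: reduction to trees.} Let $a$ be the first end of the first chain. Suppose that a connected diagram on the cores has a cycle and a leg on $a$. Take a shortest path from that leg to a cycle. If the path has more than one edge, the IHX relation at its last edge shortens it. Once the leg is adjacent to a cycle, the STU relation gives two connected diagrams, with one loop fewer and one more leg on $a$.

Thus $\Gamma'$ is a linear combination of trees with $m=\mu+q$ legs, of which $\mu-q+1$ lie on $a$. By IHX we may take the trees to be combs. Either $m\geq5$, or $\mu=3$, $q=1$ and three of the four legs lie on $a$.

\emph{Step 3: realization.} Given such a comb, choose sites at its legs, ordered according to the comb. Form the alternating sum of the knots obtained by performing the commutator move or not, and by keeping or undoing each clasp. The element $\omega_m-1$ lies in the $(m-1)$-st power of the augmentation ideal of the pure braid group. Its leading term is an iterated bracket of chords, which is the comb by STU. Each clasp contributes one chord. So the alternating sum lies in the Vassiliev filtration of degree
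$$(m-1)+\sum_i(k_i-1)=\mu-1+\sum_ik_i=n.$$
Up to sign, its symbol is the double of the comb and the chords.

Undoing clasps only splits chains into shorter chains, so $\Delta=1$ and $L_{aa}=0$ throughout. All these commutator moves are therefore silent, and $v$ vanishes on the alternating sum. Summing over the combs gives $w(\Gamma)=0$.
\end{proof}

Let $\mathfrak m$ be the maximal ideal of $\Q[[h_1,h_2]]$. We apply Proposition~\ref{prop:loops} to each coefficient of $\theta_0$. This gives $\Q$-linear maps $\Lambda_1$ on $y\Q[[y]]$ and $\Lambda_2$ on $\mathfrak m^W$, with values in $\Bbbk[[h]]$, such that for all knots
\begin{equation}\label{eq:lambda}
\theta_0=\Lambda_1(\log\Delta)+\Lambda_2(Q_0).
\end{equation}
Both maps are continuous: each coefficient of the value involves finitely many coefficients of the argument.

\subsection{Diagrams with two loops}

\begin{prop}\label{prop:two}
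There is $\gamma\in\K$ such that $\Lambda_2(f)=\gamma f(T_1,T_2)$ for all $f\in\mathfrak m^W$.
\end{prop}

\begin{proof}
Take two chains, of lengths $k,l\geq1$, with ends $a,b$ and $a',b'$. Perform the commutator move at sites on $a,a',b,b'$, in that order. Set $f=u(t_1)^ku(t_2)^l$. By \eqref{eq:chain} and Theorem~\ref{thm:clasper}, the move adds to $Q_0$ a fixed nonzero multiple of $\Sym f$. Comparing Proposition~\ref{prop:move} with \eqref{eq:lambda} gives
\begin{equation}\label{eq:eval}
\Lambda_2(\Sym f)=\sum_P\alpha_Pf(P).
\end{equation}
Here $P$ runs over the points $(t_1,t_2)=(T_\nu^{\pm1},T_{\nu'}^{\pm1})$ with $\nu\neq\nu'$, and the $\alpha_P\in\K$ do not depend on $k$ and $l$. By linearity and continuity, \eqref{eq:eval} holds on the whole ideal $(h_1h_2)$.

The Laurent polynomial $D=y(t_1)y(t_2)y(t_3)$ lies in this ideal. It is $W$-invariant and is nonzero at each $P$. Apply \eqref{eq:eval} to $D$ times an arbitrary Laurent monomial. The left side is unchanged when $W$ acts on the monomial. Distinct characters of $\Z^2$ are linearly independent, so the function $P\mapsto\alpha_P$, extended by zero, is $W$-invariant.

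On its support, the third coordinate $t_3$ must then also be one of the $T_\nu^{\pm1}$. This leaves only the orbit of $(T_1,T_2,T_3^{-1})$. Hence $\Lambda_2(\Sym f)=\gamma\,(\Sym f)(T_1,T_2)$ for all $f\in(h_1h_2)$, with $\gamma$ the common value of the $\alpha_P$ on that orbit.

The $W$-translates of $(h_1h_2)$ add up to $\mathfrak m^2$, because $h_1h_2$, $h_1h_3$ and $h_2h_3$ span the quadratic forms. Every element of $\mathfrak m^W$ is even, so it lies in $\mathfrak m^2$. Thus $\Sym$ maps $(h_1h_2)$ onto $\mathfrak m^W$.
\end{proof}

\subsection{Diagrams with one loop}\label{sub:oneloop}
We now have $\theta_0=\gamma Q_0+S$, where $S=\Lambda_1(\log\Delta)$. If $K^*$ is the mirror image of $K$, then
\begin{equation}\label{eq:S}
2S(K)=\theta_0(K)+\theta_0(K^*).
\end{equation}
Let $K_{n,n'}$ bound one standard handle with $n$ and $n'$ positive curls added to its two bands. Its Alexander polynomial is $1+nn'y$. The following lemma is proved in the Appendix.

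\begin{lem}\label{lem:twist}
For $n,n'\geq1$, the values of $\theta$ on $K_{n,n'}$ and on $K_{n,n'}^*$ are given by polynomials in $\K[n,n']$ of total degree at most $11$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:S} and Lemma~\ref{lem:twist} with $n'=1$, there is a polynomial $R\in\K[n]$ such that
\begin{equation}\label{eq:R}
\Lambda_1\big(\log(1+ny)\big)=\frac{R(n)}{(1+ny_1)(1+ny_2)(1+ny_3)}
\end{equation}
for all integers $n\geq1$. Taking $n'=n$ shows that $R(n^2)$ has degree at most $11$, so $\deg R\leq5$. On both sides of \eqref{eq:R}, the coefficient of each power of $h$ is a polynomial in $n$. Hence \eqref{eq:R} holds for every algebraic number $n$, after extending scalars. In particular $R(0)=0$, and $R=R_1n+\dots+R_5n^5$.

Factor the Alexander polynomial of an arbitrary knot as $\prod_i(1+n_iy)$. Then
$$S(K)=\sum_{k=1}^5R_k\sum_i\frac{n_i^k}{(1+n_iy_1)(1+n_iy_2)(1+n_iy_3)}.$$
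By Theorem~\ref{thm:BV} and \eqref{eq:S}, $S$ vanishes on five knots, which gives five linear equations for the $R_k$. At $T_1=T_2=1$, their matrix becomes the matrix of power sums $\sum_in_i^k$:
$$\begin{array}{c|c|rrrrr}
K&\Delta_K&k=1&2&3&4&5\\\hline
4_1&1-y&-1&1&-1&1&-1\\
6_3&1+y+y^2&1&-1&-2&-1&1\\
8_3&1-4y&-4&16&-64&256&-1024\\
8_9&1-2y-3y^2-y^3&-2&10&-29&90&-277\\
8_{12}&1-3y+y^2&-3&7&-18&47&-123
\end{array}$$
Its determinant is $50400$. Therefore $R=0$ and $S=0$, so that $\theta=\gamma Q$. The value on the trefoil gives $\gamma=1$.
\end{proof}

\section{Some topological consequences}\label{sec:cons}

\subsection{Consequences for $\theta$}
Corollary~\ref{cor:genus} makes the genus estimates computed in \cite{BV} unconditional. The symmetries observed there now follow from those of $Q$.

\begin{cor}
For any knot $K$,
$$\theta_K(T_1,T_2)=\theta_K(T_2,T_1)=\theta_K(T_1^{-1},T_2^{-1})=\theta_K(T_1,T_1^{-1}T_2^{-1}).$$
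Moreover, $\theta$ changes sign under mirror image and is unchanged when the orientation of $K$ is reversed.
\end{cor}

\begin{proof}
The polynomial $Q$ is $W$-invariant and changes sign under mirror image. Reversing the orientation multiplies a diagram with $n$ legs by $(-1)^n$, and nonzero two-loop diagrams have an even number of legs.
\end{proof}

Ohtsuki's formulas for the two-loop polynomial of torus knots and of cables \cite{Oh1} likewise hold for $\theta$.

\subsection{Consequences for the two-loop polynomial}

\begin{cor}
With the normalization \eqref{eq:trefoil}, the two-loop polynomial of any knot in $S^3$ has integer coefficients. It can be computed from a diagram in time polynomial in the number of crossings.
\end{cor}

\begin{proof}
The entries of $\Delta G$ lie in $\Z[T^{\pm1}]$. The terms $\frac12$ in \eqref{eq:theta} add up to $\frac12(\sum s-\sum\varphi_e)$. This is an integer, since the rotation number of a long plane curve has the parity of its number of double points. So $(T_2-1)Q=(T_2-1)\theta$ has integer coefficients, and Gauss's lemma gives the same for $Q$. For a diagram with $n$ crossings, \eqref{eq:theta} requires the inverse of one matrix of size $2n+1$ and the summation of $O(n^2)$ terms.
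\end{proof}

\begin{rmk}
Bar-Natan and van der Veen also conjecture a formula for the top coefficient of $\theta$ on fibered knots. We do not prove it. By Theorem~\ref{thm:main}, it is now a statement about the Kontsevich integral.
\end{rmk}

\appendix
\section{Proofs of Lemmas \ref{lem:density} and \ref{lem:twist}}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
\emph{The row and the column vanish.} For a source at any of the sites, the current of the finger is zero between its site and its free end. Hence $g_{e_kf}-g_{e_k'f}=\delta_{e_kf}$ for each site edge $f$. The dipole at the $k$-th site equals $-1$ on $e_k'$ and on the part of the finger beyond the site, and it vanishes on all the other site edges. The constants subtracted in the definition of $Y$ cancel exactly these values.

\emph{Currents can be made generic.} Take standard handles $(a^i,b^i)$ for $1\leq i\leq 2m-1$. For each ordered pair $(i,j)$ and each $1\leq d\leq6$, add a chain of length $d$. Clasp its first end with $b^i$ with multiplicity $N_{ijd}\in\Z$, and clasp its last end once with $b^j$. No band $a^i$ is clasped, so \eqref{eq:paths} gives
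$$L_{a^ia^j}=u\bar u\sum_{d=1}^6\big(N_{ijd}\,u^d+N_{jid}\,\bar u^d\big).$$
The six elements $u_\nu,\bar u_\nu$ of $\K$ are distinct and nonzero. So a polynomial $\sum_dN_{ijd}\zeta^d$ with coefficients in $\K$ can vanish at the $\bar u_\nu$ and take any prescribed values at the $u_\nu$. The linear map from the $N_{ijd}$ to the three matrices $(\ell_\nu)_{a^ia^j}$ is therefore onto over $\K$. Its values at integer points are Zariski dense.

\emph{Positions can be made generic.} Add a finger to such a surface. Put the $k$-th site on the finger, and the other sites on $m-1$ different bands $a^i$. Bring the remaining $m$ bands $a^i$ alongside the sites, and name them $\hat1,\dots,\hat m$. Choose a pure braid on these $2m$ bands in which $j$ links $\hat\jmath$ once for each $j$, and all other linking numbers vanish. Insert its $N$-th power below the sites and its $(-N)$-th power above them.

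We apply Lemma~\ref{lem:band}. A dipole at a site makes no current jump, so the effects of the two braids cancel outside them. A unit source at $e_l$ makes the current of band $l$ drop by $1$. The two braids together then displace band $\hat l$ by $Nu$. Outside the braids, this adds to the solution $-Nu$ times the dipole on $\hat l$. In both cases, the position at the $j$-th site receives a further $Nu$ times the current of $\hat\jmath$. As polynomials in $N$, the entries of $Y$ between the sites $j$ and $l$ are thus
$$\begin{array}{c|cc}
&\text{current }l&\text{position }l\\\hline
\text{current }j&\ell_{jl}&-Nu\,\ell_{j\hat l}+O(1)\\
\text{position }j&Nu\,\ell_{\hat\jmath l}+O(1)&-N^2u^2\,\ell_{\hat\jmath\hat l}+O(N)
\end{array}$$
where the $k$-th current index is omitted.

Suppose that a nonzero polynomial vanishes on all these triples. Give each entry a weight equal to its number of position indices, and take the part of the polynomial of largest weight. Extracting the corresponding power of $N$ shows that this part vanishes on the triples $(\ell_\nu)_{a^ia^j}$, with rows and columns rescaled by fixed nonzero factors. These triples are Zariski dense, which is a contradiction.
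\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twist}]
Draw identical curls, each passing first under and then over itself, after the crossing between $a$ and $b$. By Lemma~\ref{lem:band}, a curl sends $(z,\pi)$ to $(z+u\pi,\pi)$. The values on its edges are fixed linear functions of $(z,\pi)$. If the curl contains a unit source, then constants are added that depend only on which of its edges carries the source.

Put the source $f$ in the $\rho'$-th curl of one band. As in Lemma~\ref{lem:dipole}, the two initial currents solve a linear system with matrix $V^t-T^{-1}V$, where $V=\left(\begin{smallmatrix}n&1\\0&n'\end{smallmatrix}\right)$. Its determinant is $T^{-1}(1+nn'y)$, and its right side is affine in $n,n',\rho'$. After multiplication by $1+nn'y$, these currents are polynomials of degree at most $2$. So are the initial positions, because the solution vanishes on the last edge, which gives $z_a=\pi_a$ and $z_b=\pi_a+\pi_b$.

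Now let $e$ lie in the $\rho$-th curl of either band. It follows that $(1+nn'y)g_{ef}$ is a polynomial of degree at most $3$ in $n,n',\rho,\rho'$, on each of the ranges $\rho<\rho'$, $\rho=\rho'$ and $\rho>\rho'$. The finitely many edges outside the curls are treated in the same way, with the corresponding index absent.

Each term of \eqref{eq:theta} has degree at most one in each $G_\nu$. After multiplication by $\Delta_1\Delta_2\Delta_3$ it has degree at most $9$. Summing over at most two curl indices gives a polynomial in $n,n'$ of degree at most $11$. The mirror image is drawn with negative curls, and the same argument applies.
\end{proof}

\end{document}
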